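\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\PP}{\mathbb P}
\newcommand{\AAA}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\CH}{\operatorname{CH}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\title{Curves of low gonality on generic hypersurfaces, in any characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a generic hypersurface of degree $d\ge(1+\epsilon)n$ in
$\PP^n$, with $n$ large and in any characteristic, the only curves of gonality
below a fixed multiple of $n$ are rational normal curves of degree at most
$(n-4)/(d-n-1)$. In particular, the conjectures of Lang and Voisin on rational
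and elliptic curves hold in characteristic $p$ for generic hypersurfaces of
degree at least $n+n^{22/23}$, $n$ large.
\end{abstract}
\maketitle

Let $X\subset\PP^n$ be a generic hypersurface of degree $d\ge n+2$. Lang's
conjecture predicts that the rational and elliptic curves on $X$ lie in a
proper closed subset, and Voisin [V2] conjectured that the rational curves
have bounded degree. Over $\mathbb C$, Clemens [C] showed that there are no
rational curves if $d\ge 2n-1$. Voisin [V1] proved his conjecture that the same
holds for $d=2n-2$, $n\ge4$, and Ran [R] strengthened her result. Later work of
Pacienza [P], Clemens--Ran [CR], Riedl--Yang [RY] and Coskun--Riedl [CoR] shows
that for $d\ge 3n/2$ every rational curve on $X$ is a line. See [BP] and [LZ]
for recent results in this direction; a bound for all $d\ge n+2$ is claimed in
[W]. Proofs of Vojta's height inequalities in characteristic $0$ have lately
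been announced in [OAI] and [Pe]. We use none of these results.

Two questions lie outside the reach of this work. The first concerns
characteristic $p$. There the deformation argument of Clemens and Ein [E]
breaks down, because a curve on $X$ may be defined only over an inseparable
extension of the field of coefficients. Indeed Lang's conjecture is false in
general, as many Fermat hypersurfaces of general type are unirational [SK].
Riedl and Woolf [RW] proved that the generic $X$ is not uniruled and has no
rational curves if $d\ge2n-1$. As far as we know, it has not been shown for
smaller $d$, in general, that its rational curves fail to be Zariski dense.

The second question concerns curves of small gonality and arbitrary genus, for
instance hyperelliptic curves. Inequalities between genus and degree say
nothing about these, even over $\mathbb C$. Gonality bounds are known for
curves that cover $X$ ([BDELU], [BCFS], and [S] in characteristic $p$) and for
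curves in its Fano scheme of lines [BR].

In this paper we answer both questions in an asymptotically optimal range of
degrees. We work over an algebraically closed field of any characteristic. A
hypersurface is \emph{generic} if its coefficients are algebraically
independent over the prime field; over an uncountable field the very general
hypersurface is generic. A curve is integral unless we say otherwise. Its
\emph{gonality} is the least degree of a nonconstant rational function on it,
separable or not.

\begin{theorem}\label{main}
There is an absolute constant $\epsilon_0>0$ with the following property. Let
$$0<\epsilon\le\epsilon_0,\qquad n\ge\epsilon^{-23},\qquad d\ge(1+\epsilon)n,$$
and let $X\subset\PP^n$ be a generic hypersurface of degree $d$. Then every
curve on $X$ of gonality at most $\epsilon^8n$ is a rational normal curve of
degree
$$e\le\frac{n-4}{d-n-1}.$$
\end{theorem}

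Taking $\epsilon=n^{-1/23}$ gives the following.

\begin{corollary}\label{cor}
Let $n$ be sufficiently large and $d\ge n+n^{22/23}$. In every characteristic,
the rational curves on a generic hypersurface of degree $d$ in $\PP^n$ have
degree at most $(n-4)/(d-n-1)$ and lie in a closed subset of dimension at most
$2n-2-d$. The hypersurface contains no elliptic or hyperelliptic curve.
\end{corollary}

\begin{remarks}
1. The bound on $e$ says that the expected dimension $n-4-e(d-n-1)$ is
nonnegative. Such curves do exist [F], so the classification is complete.
Plane sections have gonality at most $d-1$. Hence for $d=O(n)$ and fixed
$\epsilon$, the gonality bound has the right order of magnitude.

2. For large $n$ we obtain in characteristic $p$ both the statement
conjectured by Clemens (no rational curves for $d\ge2n-2$) and the theorem of
[RY] and [CoR] (only lines for $d\ge3n/2$).

3. We do not reach the degrees $n+2\le d<n+n^{22/23}$, nor small $n$. The
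exponents have not been optimized.
\end{remarks}

The proof uses no deformation theory. Let $x$ be a generic point of a curve
$C\subset X$ of low gonality. We realize $X$ as a section of hypersurfaces in
more and more variables. This is the technique of Riedl and Yang [RY], except
that our new variables have large weight. We record how many conditions it
imposes on a section to pass through such a curve. These numbers are a
set-theoretic substitute for the ranks of the multiplication maps in [CR].
Where they stop changing, the sections in question form a linear space
(sect.~2). Theorems of Macaulay, Green and Gotzmann identify that space with the
ideal of a curve of small degree through $x$ (sect.~3). This curve generalizes
the line that appears in [V1] and [R]. Finally we show, by letting the sections
go to infinity, that it cannot move as $x$ moves along $C$, and so contains $C$
(sect.~4). The degeneration is in the spirit of Koll\'ar's note [K]. Everything
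is reduced to a lemma on covering gonality (sect.~1), which follows [RW] and
[S].

\section{Gonality and specialization}

Let $k$ be the algebraic closure of the prime field. Let $\Omega$ be an
algebraically closed field of large transcendence degree containing all our
data. For finite tuples $u,v$ from $\Omega$ we write $\delta(u/v)$ for the
transcendence degree of $k(u,v)$ over $k(v)$. We write $\loc(u/v)$ for the
variety over $\overline{k(v)}$ with generic point $u$. We call $u$
\emph{definable} over $v$ if it is fixed by $\operatorname{Aut}(\Omega/k(v))$,
that is, if it is purely inseparable over $k(v)$. Polynomials, linear spaces
and subschemes are treated as tuples through their coefficients and their
Pl\"ucker or Hilbert points. Note that $\loc(u/v)$ is definable over $(u,v)$.

Fix an integer $\gamma\ge1$, and call a curve \emph{small} if its gonality is
at most $\gamma$.

\begin{lemma}\label{spec}
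\textup{(i)} A curve is small if its function field is contained in a purely
inseparable extension of that of a small curve.

\textup{(ii)} Let $L\supset\Omega$ be an algebraically closed valued field with
residue field $\Omega$. Let $D\subset\AAA^N_L$ be a small curve through an
integral point $P$. Then there is a small curve $\bar D\subset\AAA^N_\Omega$
through the reduction of $P$, whose generic point is the reduction of a point
of $D$ with values in a valued extension of $L$.

\textup{(iii)} Consider a family of pointed closed subschemes of $\AAA^N$ over
an irreducible base. If the generic member contains a small curve through its
marked point, then so does every member.
\end{lemma}

\begin{proof}
(i) Frobenius twists have the same gonality. If $D'\to D$ is dominant and
$\varphi$ has degree at most $\gamma$ on $D'$, then some coefficient of the
characteristic polynomial of $\varphi$ over $D$ is nonconstant, and it has at
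most $\gamma$ poles.

(ii) The reduction of the projective closure of $D$ has pure dimension one. Let
$\bar D$ be a component through the reduction of $P$. Its generic point is the
centre of a valuation of $L(D)$ that extends the valuation of $L$ and has
transcendental residue extension. Choose $\varphi$ with
$[L(D):L(\varphi)]\le\gamma$. Since $L$ is algebraically closed, the induced
valuation of $L(\varphi)$ has a rational residue field. The residue field of
$L(D)$ has degree at most $\gamma$ over it. Now apply (i).

(iii) Apply (ii) to a valuation centred at the given point of the base.
\end{proof}

\begin{lemma}\label{cover}
Let $G$ be generic among the systems of polynomials that vanish at the origin
and have one of the following types:

\textup{(a)} one polynomial of weighted degree at most $D$, in $n$ variables of
weight $1$ and $t$ variables of weight $a$, where $D\ge n+1+a(t+2\gamma+1)$;

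\textup{(b)} $r<m$ polynomials of degree at most $D$ in $m$ variables, where
$rD\ge m+2\gamma$.

Then $V(G)$ contains no small curve through the origin.
\end{lemma}

\begin{proof}
Smith [S, Theorem 1.4] proves that in any characteristic a very general
complete intersection of multidegree $(d_1,\dots,d_r)$ in $\PP^m$ has covering
gonality at least $(\sum d_i-m+2)/2$. This gives (b). For (a) we adapt his
argument.

Write $z$ for the $N=n+t$ variables and suppose (a) is false. After a
translation we have a generic point $(G,z_0)$ of the incidence variety
$\mathcal I=\{G(z_0)=0\}$ and a small curve in $V(G)$ through $z_0$. On the
smooth model of this curve choose a function $\varphi$ of degree at most
$\gamma$ with a zero over $z_0$ and no pole over $z_0$. Put $s=2\gamma$. Choose
$z_1,\dots,z_s\in\AAA^N\setminus\{z_0\}$ so as to include the images of all the
other zeros and poles at finite distance.

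Let $\ell_j$ be a generic affine-linear function with $\ell_j(z_j)=0$.
Introduce variables $v_1,\dots,v_s$ of weight $a$, and let $G'(z,v)$ be generic
of weighted degree at most $D$ subject to $G'(z,\ell(z))=G$. The graph of
$\ell$ over our curve, together with $\varphi$, shows that
\begin{equation}\label{tors}
z'=(z_0,\ell(z_0))\ \text{ is torsion in }\
\CH_0\big(V(G')\cap\{v_1\cdots v_s\ne0\}\big).
\end{equation}

We claim that $(G',z')$ is generic in its own incidence variety $\mathcal I'$.
Let $\mathcal W$ be the locus over $k$ of $(G,z_0,\dots,z_s,\ell,G')$, and let
$\rho=\delta(z_1,\dots,z_s/G,z_0)$. Then
$\dim\mathcal W=\dim\mathcal I'+\rho+s(N-1)$. Replacing $G'$ by $G$ gives
another point of $\mathcal W$. At that point the fibre of
$\mathcal W\to\mathcal I'$ has dimension $\rho+s(N-1)$, because each $\ell_j$
is subject to two conditions. So $\mathcal W$ dominates $\mathcal I'$, as
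claimed.

By specialization of cycles [Fu, 20.3], \eqref{tors} remains true when $G'$ is
generic of bidegree $(n+1,t+s+1)$ and $z'$ is a generic point of $V(G')$. Here
the first degree refers to the variables of weight $1$ and the second to those
of weight $a$; the bound on $D$ allows this choice. The closure $V$ of $V(G')$
in $\PP^n\times\PP^{t+s}$ is then a smooth anticanonical divisor, of dimension
$\mu\ge2$ say. By [BS], a multiple of its diagonal is rationally equivalent to
a cycle supported on $(E\times V)\cup(V\times E)$ for some divisor $E$.

In characteristic $0$ this contradicts $H^{\mu,0}(V)\ne0$. In characteristic
$p$, replace $E$ by a smooth alteration $\tilde E$ [dJ]. The two parts of the
cycle act on $H^\mu_{\rm crys}(V)\otimes\mathbb Q$ through
$H^{\mu-2}(\tilde E)(-1)$ and $H^\mu(\tilde E)$. So all slopes of
$H^\mu_{\rm crys}(V)$ are at least $1$. On the other hand, Frobenius acts on the
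line $H^\mu(V,\OO)$ through the coefficient in $G'^{\,p-1}$ of the $(p-1)$st
power of the product of the homogeneous coordinates. This coefficient is
nonzero when $G'$ is that product, hence also for generic $G'$. Since
$H^{\mu-1}(V,\OO)=0$, the module $H^\mu(V,W\OO)$ is free of rank one with
bijective Frobenius. By [I, II.3.5] it contributes a slope $0$, a
contradiction.
\end{proof}

\section{Adding variables}

Fix an integer $a$ with $1\le a\le d/2$. Let $S_j$ be the space of polynomials
of degree at most $j$ in $z_1,\dots,z_n$, identified with forms of degree $j$
on $\PP^n$. Introduce variables $w_1,w_2,\dots$ of weight $a$. Let $B_t$ and
$B'_t$ be the spaces of polynomials in $z,w_1,\dots,w_t$ of weighted degree at
most $d$ and $d-a$ respectively.

Let $F\in B_0=S_d$ be generic, and let $\theta$ be any tuple. Let $\Sigma$ be
either empty or a single point of $\AAA^n$ whose coordinates belong to
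$\theta$. Choose $A_t\in S_a$ and $G_t\in B'_t$, for $t=1,2,\dots$, generic and
independent over $(F,\theta)$. Set
$$F_0=F,\qquad F_t=F_{t-1}+(w_t-A_t)G_t,\qquad
\xi_t=(\theta,A_1|_\Sigma,\dots,A_t|_\Sigma).$$
Thus $F_{t-1}$ is obtained from $F_t$ by putting $w_t=A_t$. The tuples
$(F_t,A_t)$ and $(F_{t-1},A_t,G_t)$ determine each other. Our basic invariant
is
$$h_t=\dim S_a-\delta(A_t/F_t,\xi_t).$$

The locus over $k$ of $(\theta,F_t,A_1,\dots,A_t)$ is
$$\{(\theta',F',A') : (\theta',F'|_{w=A'})\in\loc(\theta,F/k)\}.$$
It is invariant under $GL_t(k)$ acting on $w$ and $A$ simultaneously, so this
group takes generic points to generic points. We refer to this as
\emph{symmetry}. It shows that $\loc(A_i/F_t,\xi_t)$ has codimension $h_t$ for
every $i\le t$.

For $i\le t\le t'$, the independence of the later $A_j,G_j$ gives
\begin{equation}\label{incl}
\loc(A_i/F_t,\xi_t)=\loc(A_i/F_{t'},\xi_{t'},A_{t+1},\dots,A_{t'})
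\subset\loc(A_i/F_{t'},\xi_{t'}).
\end{equation}
Hence $h_t$ is nonincreasing. Put $c_t=\dim B_t-\delta(F_t/\xi_t)\ge0$.
Computing $\delta(F_t,A_t/\xi_{t-1})$ in two ways, we find
\begin{equation}\label{sum}
h_t-\#\Sigma=c_{t-1}-c_t.
\end{equation}

A \emph{plateau} is an interval of integers $(\alpha,\beta]$ on which $h_t$ is
constant. Its length is $\beta-\alpha$.

\begin{proposition}\label{plateau}
Let $(\alpha,\beta]$ be a plateau of length at least $3$, with value $h$. There
is a linear subspace $J\subset S_a$ of codimension $h$, vanishing on $\Sigma$
and definable over $(F,\theta)$, with the following properties.

\textup{(i)} If $\alpha+2\le t\le\beta$, then $\loc(A_i/F_t,\xi_t)=A_i+J$ for
all $i\le t$, and $A_{\alpha+1},\dots,A_t$ are independent over $(F_t,\xi_t)$.

\textup{(ii)} If $\alpha+3\le t\le\beta$, put
$\eta_t=(\xi_t,J,A_1+J,\dots,A_t+J)$. Then $Z_t=\loc(F_t/\eta_t)$ is invariant
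under translation by the linear space
$$\mathfrak J_t=JB'_t+\sum_{i\le t}(w_i-A_i)B'_t.$$

\textup{(iii)} If $f\in S_a$ vanishes on $\Sigma$ and the image of $fS_{d-a}$
in $S_d/JS_{d-a}$ has dimension less than $\beta-\alpha-3$, then $f\in J$.

Moreover, the subspace attached to a later plateau contains $J$.
\end{proposition}

\begin{proof}
(i) Let $\alpha<i\le t$. By \eqref{incl}, the locus of $A_i$ over
$(F_t,\xi_t,A_{i+1},\dots,A_t)$ has codimension $h_i=h$. The locus
$\Theta_i=\loc(A_i/F_t,\xi_t)$ has the same codimension. This proves the
independence. By symmetry, any two of $A_1,\dots,A_t$ are then independent over
$(F_t,\xi_t)$.

For $i\ne j$ and $\lambda\in k^*$, the locus of $A_i+\lambda A_j$ is therefore
the closure of $\Theta_i+\lambda\Theta_j$. By symmetry it too has codimension
$h$. Thus all the translates of $\Theta_i$ by points of $\lambda\Theta_j$
coincide. So the stabilizer of $\Theta_i$ in $S_a$ contains the irreducible
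variety $\lambda(\Theta_j-A_j)$, which passes through $0$ and has dimension
$\dim\Theta_i$. This variety must be the identity component $J$ of the
stabilizer, and both $\Theta_i$ and $\Theta_j$ are cosets of $J$. The closed
subgroup $J$ is stable under all $\lambda\in k^*$, so it is a linear subspace,
even in characteristic $p$. It vanishes on $\Sigma$ because $A_i|_\Sigma$ is
part of $\xi_t$. By \eqref{incl}, $J$ does not depend on $t$, and it is
contained in the subspace of any later plateau.

To see that $J$ is definable over $(F,\theta)$, take $t=\alpha+3$. Expand $F_t$
as a polynomial in $z$ and the $w_i-A_i$. Its coefficients other than those of
$F$, together with the coefficients of the $A_i$, form a set $\mathcal E$ that
is algebraically independent over $k(F,\theta)$. Since $J$ is algebraic over
$(F_{t-1},\xi_{t-1})$, it is algebraic over $(F,\theta)$ and the elements of
$\mathcal E$ that do not involve the index $t$. By symmetry the same holds for
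every index. Every element of $\mathcal E$ involves some index, so $J$ is
algebraic over $(F,\theta)$. It is also definable over the purely
transcendental extension $k(F,\theta,\mathcal E)$, hence over $(F,\theta)$.

(ii) By (i) for $t-1$, the tuple $\eta_t$ is algebraic over
$(F_{t-1},\xi_{t-1},A_t)$. So $G_t$ is generic over $(F_{t-1},A_t,\eta_t)$, and
therefore
$$F_t+(w_t-A_t)B'_t\subset Z_t.$$
By (i), the pair $(F_t,A_t)$ is a generic point of $Z_t\times(A_t+J)$ over
$\eta_t$. Hence $Z_t$ is invariant under $(w_t-A)B'_t$ for every $A\in A_t+J$.
By symmetry the same holds with any $i\le t$ in place of $t$. These spaces span
$\mathfrak J_t$.

(iii) Let $t=\alpha+3$ and $I=(t,\beta]$. For $c\in\AAA^I$, let $F(c)\in B_t$
be obtained from $F_\beta$ by putting $w_i=A_i+c_if$ for $i\in I$. Then
$F(c)-F_t\in fB'_t$. Putting $w_i=A_i$ for $i\le t$ identifies
$B_t/\mathfrak J_t$ with $S_d/JS_{d-a}$. So the image of $fB'_t$ in
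$B_t/\mathfrak J_t$ has dimension less than $\#I$. It follows that there is a
curve through $0$ in $\AAA^I$ along which $F(c)-F_t\in\mathfrak J_t$.

For $c$ on this curve we have $F(c)\in Z_t$ by (ii). So $(\xi_t,F(c))$ is a
specialization of $(\xi_t,F_t)$ over $k$. Since the $A_i,G_i$ with $i\in I$ are
generic, and $f|_\Sigma=0$, the tuple
$(\xi_\beta,F_\beta,(A_i+c_if)_{i\in I})$ is a specialization of
$(\xi_\beta,F_\beta,(A_i)_{i\in I})$ over $k$. By (i), the point
$(A_i+c_if)_{i\in I}$ lies on one of the finitely many conjugates of
$\prod_{i\in I}(A_i+J)$ over $k(F_\beta,\xi_\beta)$. Only one of these passes
through the generic point $(A_i)_{i\in I}$. Thus $c_if\in J$ for all $i$ and
all $c$ on the curve, and $f\in J$.
\end{proof}

\section{The curve attached to a point}

From now on $\epsilon,n,d$ are as in Theorem \ref{main}, and
$$K=2\lceil5/\epsilon\rceil,\qquad a=K^6,\qquad
\gamma=\lfloor\epsilon^8n\rfloor,\qquad T=2\lceil3n/K^7\rceil.$$
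If $\epsilon_0$ is small enough, then $K$ exceeds any given constant, and
$$n\ge K^{22},\qquad\gamma\le n/K^7,\qquad d\ge n+10n/K.$$
Consequently
\begin{equation}\label{room}
d-a\ge n+1+a(T+2\gamma+1).
\end{equation}
Call a plateau \emph{long} if its length is at least $Ka$ and its value is at
most $Ka/2$.

\begin{lemma}\label{pure}
Let $J$ be the subspace of a long plateau, and let $R\subset\PP^n$ be the pure
one-dimensional part of the scheme $V(J)$, possibly empty. Then $\deg R\le K$,
and $J$ consists of all forms of degree $a$ that vanish on $R$ and on $\Sigma$.
\end{lemma}

\begin{proof}
Let $S$ be the homogeneous coordinate ring of $\PP^n$, let $I=(J)$, and let
$\ell$ be a general linear form. Put $e_j=\dim(S/(I,\ell))_j$. We use Green's
restriction theorem, Macaulay's growth bound and Gotzmann's persistence theorem
[BH, 4.2 and 4.3]. All three hold in every characteristic.

Write $h=\sum_{i=1}^a\binom{k_i}{i}$ with $k_a>\dots>k_1\ge0$. Since
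$h\le Ka/2<\binom{a+2}{2}$, we have $k_i\le i+1$ for all $i$. If equality holds
for exactly $e'$ indices, these are the largest ones, and so $h\ge e'a/2$.
Green's theorem gives
$$e_a\le\sum_i\binom{k_i-1}{i}=e'\le K\le a.$$
By Macaulay's bound, $e_j$ is nonincreasing for $j\ge a$. By Gotzmann's
theorem, it stays constant as soon as two consecutive values agree. Hence $e_j$
equals a constant $e\le K$ for $j\ge a+K$. Thus $\dim V(J)\le1$ and
$\deg R=e$.

For $j>a$, the Hilbert function of $S/I$ increases by at most $e_j$ from degree
$j-1$ to degree $j$. That of $S/I_R$ increases by at least $e$. Therefore
$$\dim(I_R/I)_d\le\dim(I_R/I)_a+\sum_{j>a}(e_j-e)\le h+K^2<Ka-3.$$
By Proposition \ref{plateau}(iii), every $f\in(I_R)_a$ vanishing on $\Sigma$
lies in $J$. The reverse inclusion is clear.
\end{proof}

We call $\Gamma=R_{\rm red}$ the \emph{support} of the plateau. It is empty or
a reduced, possibly reducible, curve of degree at most $K$, and it is definable
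over $(F,\theta)$. It is cut out set-theoretically by forms of degree $K$. The
multiplicities of $R$ are at most $K$, so
\begin{equation}\label{power}
I_\Gamma^K\subset I_R.
\end{equation}

Now let $C$ be a small curve on $X=V(F)$, and let $x$ be a generic point of $C$
over $(F,C)$. We may assume that $x\in\AAA^n$. Choose the $A_t,G_t$ generic
over $(F,C,x)$. We apply sect.~2 twice. First take $\theta=x$ and
$\Sigma=\{x\}$.

\begin{proposition}\label{first}
There is a long plateau $(\alpha,\beta]\subset(T/2,T]$ of length at least
$T/(5K)$. Its support $\Gamma$ contains $x$.
\end{proposition}

\begin{proof}
We have $c_0=\delta(x/k)-\delta(x/F)<n$. By \eqref{sum} and monotonicity,
$1\le h_t\le1+n/t$, which is at most $Ka/2$ for $t>T/2$. So $(T/2,T]$ splits
into at most $Ka/2$ maximal plateaus. Those that are not long have total length
at most $K^2a^2/2\le T/4$.

As we pass from one long plateau to a later one, $J$ grows strictly. By Lemma
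\ref{pure}, $R$ then shrinks strictly. Since $R$ is pure, its degree drops.
Hence there are at most $K+1$ long plateaus, and one of them has length at
least $T/(4K+4)\ge T/(5K)$.

Suppose that $x\notin\Gamma$. Choose a form $g$ of degree $K$ that vanishes on
$\Gamma$ but not at $x$. Let $t=\beta$ and $P=(x,A_1(x),\dots,A_t(x))$. The
graph of $(A_1,\dots,A_t)$ over $C$ is a small curve in $V(F_t)$ through $P$.
By Lemma \ref{spec}(iii), every member of $Z_t$ contains a small curve through
$P$.

Let $G\in B'_t$ be generic subject to $G(P)=0$. We can write
$$G=\sum_j(z_j-x_j)H_j+\sum_i(w_i-A_i)H'_i,$$
where $H_j\in B'_t$ and $H'_i$ has weighted degree at most $d-2a$. By Lemma
\ref{pure} and \eqref{power}, we have $g^K(z_j-x_j)\in J$. Thus
$g^KG\in\mathfrak J_t$, and Proposition \ref{plateau}(ii) gives
$F_t+\kappa g^KG\in Z_t$ for all scalars $\kappa$. Letting $\kappa\to\infty$,
we obtain a small curve through $P$ in $V(g^KG)$. As $g(P)\ne0$, it lies in
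$V(G)$. By \eqref{room}, this contradicts Lemma \ref{cover}(a).
\end{proof}

Next we forget $x$ and remember only $\Gamma$. Apply sect.~2 again, with the
same $A_t,G_t$, but with $\theta=\Gamma$ and $\Sigma=\emptyset$. Write
$$h'_t=\dim S_a-\delta(A_t/F_t,\Gamma)$$
for the resulting sequence. The symbols $h,J,\xi_t$ keep their meaning from the
first application.

\begin{proposition}\label{second}
The sequence $h'_t$ has a long plateau of length at least $n/(20K^9)$ whose
support is $\Gamma$.
\end{proposition}

\begin{proof}
Let $\alpha+2<t\le\beta$, and put $s_t=\delta(\xi_t/F_t,\Gamma)$. Since $x$
lies on the curve $\Gamma$, we have $s_t\le t+1$. By Proposition
\ref{plateau}(i), $\Gamma$ is algebraic over $(F_t,\xi_t)$. Hence
\begin{align*}
h-h'_t&=\delta(A_t/F_t,\Gamma)-\delta(A_t/F_t,\Gamma,\xi_t)\\
&=\delta(\xi_t/F_t,\Gamma)-\delta(\xi_t/F_t,\Gamma,A_t)=s_t-s_{t-1}.
\end{align*}
So the numbers $h-h'_t$ are nonnegative and nondecreasing, and their sum is at
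most $T+1$. With $U=\beta-\alpha\ge T/(5K)$, it follows that
$$0\le h-h'_t\le2(T+1)/U\le11K\qquad\text{for }\alpha+2<t\le\alpha+U/2.$$
In this range $h'_t$ therefore has a plateau of length at least
$$\frac{U/2-3}{11K+1}\ge\frac{T}{120K^2}\ge\frac n{20K^9}.$$
This plateau is long. Let $J'$ be its subspace and $\Gamma'$ its support.

For $t$ at the end of this plateau,
$\loc(A_t/F_t,\xi_t)\subset\loc(A_t/F_t,\Gamma)$. Thus $J\subset J'$, with
$\dim J'/J\le11K$, and $\Gamma'\subset\Gamma$. Suppose that a component
$\Gamma_1$ of $\Gamma$ is not in $\Gamma'$. Choose a form $g$ of degree $K$
that vanishes on $\Gamma'$ but not on $\Gamma_1$. By Lemma \ref{pure} and
\eqref{power}, $J'$ contains $g^KS_{a-K^2}$. The restriction of this space to
$\Gamma_1$ has dimension greater than $a-K^2>11K$, while $J$ restricts to zero.
This is a contradiction.
\end{proof}

\section{Conclusion}

\begin{proposition}\label{constant}
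The curve $C$ is a component of $\Gamma$. In particular $\deg C\le K$.
\end{proposition}

\begin{proof}
Suppose not. Since $x\in\Gamma$ and $x$ is generic on $C$, the curve $\Gamma$
is not defined over any field over which $x$ remains generic on $C$. Thus
$\Gamma$ moves as $x$ moves along $C$. We shall see that it has no room to do
so.

\smallskip
\emph{Step 1: a family of small curves.}
Let $I$ be the plateau of Proposition \ref{second}, $t$ its last element, and
$J'$ its subspace. We have $(I_\Gamma^K)_a\subset J'\subset I_\Gamma$. Put
$$\eta=\big(\Gamma,J',(A_i+J')_{i\in I}\big),\qquad Y=\loc(\eta/F_t).$$
By Proposition \ref{plateau}(i), $\eta$ is algebraic over $(F_t,\Gamma)$, and
$(A_i)_{i\in I}$ is generic in $\prod_{i\in I}(A_i+J')$ over $(F_t,\eta)$.

Let $\Lambda\cong\PP^s$ be the span of $\Gamma$, so that $s+1\le2K$, and let
$m=n-s$. Choose new coordinates $z_0,\dots,z_s,v_1,\dots,v_m$ on $\PP^n$ such
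that $\Lambda=\{v=0\}$ and $z_0$ vanishes on no component of $\Gamma$. We
evaluate forms in the chart $z_0=1$.

A point $y\in Y$ consists of a subscheme $\Gamma_y$, a subspace $J_y$, and
cosets of $J_y$ indexed by $I$. As $\eta$ is the generic point of $Y$, it has
an affine neighbourhood $Y^\circ$ on which the following hold.
\begin{itemize}
\item $\Gamma_y$ is a reduced curve in $V(J_y)$, with the same Hilbert
polynomial as $\Gamma$ and no component in $\{z_0=0\}$.
\item The map $y\mapsto\Gamma_y$ has finite fibres.
\item The span of $\Gamma_y$ is the graph $v=\lambda_y(z)$ of a linear map
$\lambda_y$ that depends regularly on $y$. Here $\lambda_\eta=0$.
\item The cosets are $W_i(y)+J_y$, for morphisms $W_i:Y^\circ\to S_a$.
\end{itemize}
We claim:
\begin{itemize}
\item[$(*)$] For any forms $Q_i\in(I_\Gamma^K)_a$, $i\in I$, over any
algebraically closed extension of $\Omega$, there is a small curve in $Y^\circ$
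through $\eta$, at each point $y$ of which the forms $A_i+Q_i-W_i(y)$ vanish on
$\Gamma_y$.
\end{itemize}

To see this, let $L_0$ be the algebraic closure of $k(F_t,A_1,\dots,A_t,C)$.
The point $x$ is generic on $C$ over $L_0$. Since $\Gamma$ is definable over
$(F,x)$ and $J'$ is definable over $(F,\Gamma)$, the tuple $\eta$ is purely
inseparable over $L_0(x)$. It is not defined over $L_0$, by our assumption. By
Lemma \ref{spec}(i), its locus over $L_0$ is a small curve in $Y$. Along this
curve, $A_i$ lies in the $i$th coset. Now $(A_i)_{i\in I}$ is generic in
$\prod(A_i+J')$ over $(F_t,\eta)$. So Lemma \ref{spec}(iii) allows us to
replace the $A_i$ by $A_i+Q_i$ for arbitrary $Q_i\in J'$. This proves $(*)$.

\smallskip
\emph{Step 2: letting the $Q_i$ go to infinity.}
Put $M=K^6/2$ and $D=K^5/2$. Choose forms $g_0,\dots,g_s$ of degree $K$ in $z$
that cut out $\Gamma$ set-theoretically in $\Lambda$. Split $I$ into a set
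$I_0$ with $s+1$ elements and its complement $I_1$.

For each $i\in I_1$, let $p_{i1},\dots,p_{iM}$ be distinct points of
$\Gamma\cap\{z_0=1\}$. Let $L_{ij}(z)$ be polynomials of degree less than $M$
with $L_{ij}(p_{ij'})=\delta_{jj'}$. Let $\Phi_{ij}(v)$ be any polynomials of
degree at most $D$ without constant term.

We apply $(*)$ over an algebraic closure of $\Omega((\tau))$. For the indices
in $I_0$ we take the forms $\tau^{-1}g_0^K,\dots,\tau^{-1}g_s^K$. For
$i\in I_1$ we take
$$Q_i=\tau^{-1}\sum_{j=1}^ML_{ij}(z)\,\Phi_{ij}(v/\tau)^K.$$
All of these have degree at most $a$. After homogenizing with $z_0$, they lie
in $(I_\Gamma^K)_a$.

Embed the resulting small curve in $Y^\circ\times\AAA^{m(s+1)}$ by
$y\mapsto(y,\mu)$, where $\mu=\lambda_y/\tau$. It passes through $(\eta,0)$.
Lemma \ref{spec}(ii) gives a small curve over $\Omega$ through $(\eta,0)$,
whose generic point $(\bar y,\bar\mu)$ is the reduction of a point $(y,\mu)$ of
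the first curve. As $\mu$ is integral, $\lambda_{\bar y}=0$. Thus
$\Gamma_{\bar y}\subset\Lambda$.

Let $p$ be a point of $\Gamma_{\bar y}$ with $z_0=1$. By flatness it is the
reduction of a point $\tilde p\in\Gamma_y$, and we have
$v(\tilde p)/\tau=\mu(z(\tilde p))$. By $(*)$, the element
$Q_i(\tilde p)=(W_i(y)-A_i)(\tilde p)$ is integral. So $\tau Q_i(\tilde p)$
reduces to zero. This means that
$$g_0(p)=\dots=g_s(p)=0,\qquad
\sum_jL_{ij}(p)\,\Phi_{ij}(\bar\mu(p))^K=0\quad(i\in I_1).$$
The first equations give $\Gamma_{\bar y}\subset\Gamma$, and hence
$\Gamma_{\bar y}=\Gamma$. Because $y\mapsto\Gamma_y$ has finite fibres, the
limit curve lies in $\{\eta\}\times\AAA^{m(s+1)}$. Taking $p=p_{ij}$ in the
remaining equations, we conclude that the scheme
\begin{equation}\label{limit}
\{\mu\in\AAA^{m(s+1)} : \Phi_{ij}(\mu(p_{ij}))=0\text{ for all }i\in I_1,\
1\le j\le M\}
\end{equation}
contains a small curve through the origin.

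The points $p_{ij}$ may be generic on any prescribed components of $\Gamma$. By
Lemma \ref{spec}(iii), the conclusion therefore holds for all choices of
$p_{ij}\in\Gamma\cap\{z_0=1\}$, whether distinct or not.

\smallskip
\emph{Step 3: the contradiction.}
Choose points $q_0,\dots,q_s$ of $\Gamma\cap\{z_0=1\}$ that span $\Lambda$.
Then $\mu\mapsto(\mu(q_0),\dots,\mu(q_s))$ identifies $\AAA^{m(s+1)}$ with
$(\AAA^m)^{s+1}$. Put $r=\lceil2n/D\rceil$, so that $r<m$ and
$rD\ge m+2\gamma$. The number of pairs $(i,j)$ is
$$(\#I-s-1)M\ge\frac n{50K^3}\ge\frac{9n}{K^4}\ge(s+1)r.$$
So for each $c=0,\dots,s$ we can reserve $r$ pairs $(i,j)$, for which we take
$p_{ij}=q_c$ and $\Phi_{ij}$ generic. For all other pairs we take
$\Phi_{ij}=0$.

Then \eqref{limit} is a product of $s+1$ complete intersections of the kind
considered in Lemma \ref{cover}(b). Our small curve has a nonconstant
projection to one of the factors. Its image is a small curve through the
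origin, which contradicts that lemma.
\end{proof}

We can now finish the proof of Theorem \ref{main}. Let $C\subset X$ be a small
curve, of degree $e$ and spanning a $\PP^s$. By Proposition \ref{constant},
$s\le e\le K$. In suitable coordinates on its span, $C$ is a component of the
intersection of $s-1$ cones over plane curves of degree at most $e$. So such
curves depend on at most $(s+1)n+K^3$ parameters.

To contain $C$ imposes at least
$$\sum_{j=0}^d\min(j+1,e)\ge ed-K^2$$
conditions on a form of degree $d$. Since $F$ is generic,
$$ed-K^2\le(s+1)n+K^3.$$
If $e\ge s+1$, this gives $d-n\le2K^3$, which is false. Hence $e=s$, and $C$ is
a rational normal curve.

Rational normal curves of degree $e$ in $\PP^n$ depend on $(n+1)(e+1)-4$
parameters, and each imposes $de+1$ conditions. So those on $X$ form a family
of dimension at most $n-4-e(d-n-1)$, and there are none if this number is
negative. This proves Theorem \ref{main}. The finitely many families that occur
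sweep out a subset of dimension at most $2n-2-d$, which gives Corollary
\ref{cor}.\qed

\end{document}
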